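\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,enumerate,amsthm}

\newcommand{\alg}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Rd}{\widehat{\mathcal{R}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Exact Haag duality for cones in periodic gapped ground states with an area law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine which cones satisfy Haag duality in a periodic gapped ground state of a two-dimensional spin system that obeys the area law. A cone satisfies Haag duality if and only if the two half-planes of which it is the intersection do. A half-plane can violate it only if its edge is parallel to a lattice vector of length at most $2\sigma/\log 2$, where $\sigma$ is the constant in the area law. Thus duality holds exactly for every cone whose sides avoid finitely many rational directions. For the remaining cones it holds after widening the cone by a fixed distance. Every finite set of rational directions occurs as the exceptional set of such a state.
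\end{abstract}

\section{Introduction}
The superselection theory of anyons in a planar spin system is built on the von Neumann algebras $\R(\Lambda)$ generated, in the ground state representation, by the observables in a cone $\Lambda$. Its main technical input is \emph{Haag duality}, the identity $\R(\Lambda^c)'=\R(\Lambda)$. The same identity expresses uniqueness of purifications for the bipartition into $\Lambda$ and $\Lambda^c$~\cite{vLSW}. Naaijkens~\cite{Naa} proved it for cones in Kitaev's toric code~\cite{Kit}. Here we study it without reference to a particular model.

The result of~\cite{Naa} has been extended to abelian quantum double models~\cite{FN} and, for coarse-grained cones, to all quantum double and Levin--Wen models~\cite{OPR}. Duality has also been derived from axioms for local topological order~\cite{NPW} and from the entanglement bootstrap axioms~\cite{KO}. Liu and van Luijk~\cite{LvL} characterized it by the vanishing of a conditional mutual information, and deduced it from a strict area law, which prescribes entropies up to $o(1)$. The picture is different for general gapped states. A single non-abelian anyon destroys Haag duality, and even Ogata's approximate version~\cite{Oga} of it~\cite{WW}. Liu et al.~\cite{Liu} showed that approximate duality implies exact duality for all but countably many cones with a given apex and axis. They also showed that in the cluster state a cone satisfies duality precisely when neither of its sides has slope $\pm1$.

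We prove that the behaviour of the cluster state is the general one. Let $\omega$ be a periodic gapped ground state whose entanglement entropy is bounded by a multiple of the perimeter. Then Haag duality holds for \emph{every} cone whose sides avoid a finite set of rational directions, and this set is bounded explicitly in terms of the constant in the area law. For the other cones, duality is decided by the two boundary lines separately. Even when it fails, $\R(\Lambda^c)'$ is contained in the algebra of the $s$-neighbourhood of $\Lambda$, with $s$ independent of $\Lambda$. This last property is \emph{bounded spread Haag duality}. It implies approximate duality, and it is the form of duality used in~\cite{Bha} to construct the braided category of sectors.

We do not assume commuting interactions, frustration freeness, approximate duality, or any decay of mutual information. The gap is used only through purity and exponential clustering. Periodicity cannot be omitted, by~\cite{WW}, and the exceptional directions really occur. The area law is a hypothesis: we do not derive it from the infinite-volume gap. It is, however, known throughout the gapped phases of the models above, and for limits of unique, uniformly gapped finite-volume ground states (see Section~\ref{sec:setting}).

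The proof in~\cite{Naa} uses string operators, which are not available here. We work with conditional entropies instead, following~\cite{LvL}. The difficulty is that the area law controls entropies only up to terms of the order of the perimeter, whereas duality requires a combination of them to vanish exactly. We show that a failure of duality within a strip along the boundary costs at least $\log 2$, and that the costs of its translates add up. A disc of diameter $L$ meets about $|u|L$ lattice lines parallel to a primitive vector $u$, so the area law bounds $|u|$. A second argument, which uses clustering on many length scales, shows that every failure of duality is visible in a strip of finite width.

Section~\ref{sec:setting} fixes the setting and collects what we need about conditional entropy. The main theorem is stated and proved in Section~\ref{sec:haag}. In Section~\ref{sec:ex} we show that it is sharp, and we find all regions for which the toric code satisfies duality.

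\section{The setting}\label{sec:setting}
Let $\Gamma\subset\mathbb{R}^2$ be a locally finite set of sites that is invariant under $\Z^2$. Any periodic lattice takes this form after a linear change of coordinates. Each site carries a copy of $M_d(\mathbb{C})$, and $\alg{A}$ is the quasi-local algebra. For a region $X\subset\mathbb{R}^2$ we write $\alg{A}(X)$ for the algebra of the sites in $X$, and $|X|$ for their number. We call $X$ finite if $|X|<\infty$.

Let $\omega$ be a pure state, with GNS representation $(\pi,\mc{H},\Omega)$. We identify $\alg{A}$ with $\pi(\alg{A})$ and put
\[
\R(X)=\alg{A}(X)'',\qquad \Rd(X)=\R(X^c)'.
\]
Both algebras increase with $X$, and $\R(X)\subset\Rd(X)$. The region $X$ satisfies \emph{Haag duality} if they are equal. This holds for $X$ if and only if it holds for $X^c$. For finite $X$, let $S(X)$ be the von Neumann entropy of $\omega$ restricted to $\alg{A}(X)$.

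\begin{definition}
The state $\omega$ is \emph{periodic} if it is invariant under $\Z^2$. It is \emph{exponentially clustering} if there are $c,\mu>0$ such that
\begin{equation}\label{eq:cluster}
|\omega(ab)-\omega(a)\omega(b)|\le e^{c|X|-\mu\dist(X,Y)}\norm{a}\norm{b}
\end{equation}
for all disjoint finite $X,Y\subset\Gamma$ and $a\in\alg{A}(X)$, $b\in\alg{A}(Y)$. It obeys the \emph{area law} with constant $\sigma>0$ if
\begin{equation}\label{eq:area}
S(X)\le\sigma(1+\diam X)\qquad\text{for all bounded convex }X\subset\mathbb{R}^2.
\end{equation}
\end{definition}

A ground state of a periodic finite-range interaction is \emph{gapped} if zero is a simple isolated eigenvalue of its GNS Hamiltonian. Such a state is pure and satisfies~\eqref{eq:cluster}, even with a prefactor linear in $|X|$~\cite{HK,NS}. Condition~\eqref{eq:area} follows from the usual bound $S(X)\le C|\partial X|$. That bound holds for quantum double and Levin--Wen models, and it is preserved within gapped phases~\cite{MAVV}. By the recent preprint~\cite[Thm.~1.1]{OAI}, it also holds for the unique ground state of any finite-range Hamiltonian on a box in $\Z^2$, with $C$ depending only on $d$, the range, the interaction strength and the gap. It therefore passes to limits of such states with a uniform gap. These results supply examples and are not used in the proofs.

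\begin{definition}
A \emph{half-plane} with outer unit normal $n$ is a set $\{x:n\cdot x<a\}$ or $\{x:n\cdot x\le a\}$. It is \emph{rational} if its edge is parallel to a non-zero vector of $\Z^2$. Two half-planes are \emph{transverse} if their edges are not parallel, and their intersection is then called a \emph{cone}.
\end{definition}

Sectors with opening angle larger than $\pi$ are complements of cones. We write $X^{+s}=\{x+y:x\in X,\ |y|\le s\}$, so that $H^{+s}=H+sn$ for a half-plane.

To measure the failure of duality for $A$ inside a region $F$ disjoint from $A$, we put
\begin{equation}\label{eq:K}
\K(A,F):=\Rd(A)\cap\R(A\cup F)=\bigcap_m\R\bigl(A\cup(F\setminus F_m)\bigr),
\end{equation}
where the $F_m$ are finite and increase to $F$. The equality holds because both sides are the commutant of $\alg{A}(F)$ in $\R(A\cup F)$. In particular $\K(A,F)$ does not change when $F$ is modified in finitely many sites. Since $\pi$ is irreducible, $\K(A,A^c)=\Rd(A)$.

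On a separable Hilbert space, a von Neumann algebra is injective if and only if it is generated by an increasing sequence of finite-dimensional algebras. Injectivity is preserved under increasing joins, decreasing intersections, and adding or removing a matrix tensor factor~\cite{Con}, \cite[Ch.~XV--XVI]{Tak}. We say that $\mc{P}$ is \emph{attached to $A$} if it is injective and $\R(A)\subset\mc{P}\subset\Rd(A)$. Examples are the algebras $\K(A_0,F)\vee\R(A)$ with $A_0\subset A$, and increasing joins of these. If $\mc{P}$ is attached to $A$ and $C$ is finite, then
\[
\mc{P}=\alg{A}(C\cap A)\otimes\mc{P}^C,\qquad\text{where }\mc{P}^C:=\mc{P}\cap\alg{A}(C)'.
\]

We shall condition entropies on such algebras. Let $\rho$ be a normal state on the bounded operators of a separable Hilbert space, let $\mc{X}\cong M_k(\mathbb{C})$ be a unital subalgebra, and let $\mc{P}\subset\mc{X}'$ be a von Neumann algebra. Let $\psi$ be the product of the normalized trace on $\mc{X}$ with $\rho|_{\mc{X}'}$. Define
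\begin{equation}\label{eq:frenkel}
S(\mc{X}|\mc{P})_\rho=\log k-\int_1^\infty\Bigl(\frac{E(\rho-t\psi)}{t}+\frac{E(\psi-t\rho)}{t^2}\Bigr)dt,
\end{equation}
where $E(\varphi)=\max\{\varphi(a):a\in\mc{X}\vee\mc{P},\ 0\le a\le 1\}$. For finite-dimensional $\mc{P}$ this is the usual conditional entropy, by Frenkel's formula for the relative entropy~\cite{Fre} in the form given in~\cite{HT}. See~\cite[App.~C]{vLW} for its extension to injective algebras.

\begin{lemma}\label{lem:cont}
If $\mc{P}_n$ increases or decreases to $\mc{P}$, then $S(\mc{X}|\mc{P}_n)_\rho\to S(\mc{X}|\mc{P})_\rho$.
\end{lemma}
\begin{proof}
The maxima $E(\varphi)$ converge. In the increasing case this follows from Kaplansky's density theorem. In the decreasing case, a weak cluster point of the maximizers lies in $\bigcap_n(\mc{X}\vee\mc{P}_n)=\mc{X}\vee\mc{P}$. Since $\rho\le k^2\psi$, the first term of the integrand vanishes for $t\ge k^2$, and dominated convergence applies.
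\end{proof}

The standard finite-dimensional facts therefore extend to injective $\mc{P}$. The conditional entropy decreases when $\mc{P}$ grows, its absolute value is at most the entropy of $\rho|_{\mc{X}}$, and it obeys the chain rule
\[
S(\mc{X}\otimes\mc{Y}|\mc{P})=S(\mc{X}|\mc{P})+S(\mc{Y}|\mc{X}\vee\mc{P}).
\]
By the Alicki--Fannes inequality~\cite{AF}, changing $\rho$ by $\varepsilon$ in norm changes it by at most $4\varepsilon\log k+o(1)$ as $\varepsilon\to0$, where the last term depends on $\varepsilon$ only.

When no state is indicated, it is $\omega$. For disjoint regions with $X$ finite we write $S(X|A)=S(\alg{A}(X)|\R(A))$ and
\[
I(X:Y|A)=S(X|A)-S(X|A\cup Y)\in[0,2S(X)].
\]
For infinite $X$ we take the supremum over finite subsets, and we omit $A$ if it is empty. This conditional mutual information is symmetric and increasing in $X$ and $Y$, and obeys the chain rule. It changes by at most $2\log d$ when a site is added to one of the three regions.

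If $C$ and $B$ are finite and disjoint, purity gives $S(C|(B\cup C)^c)=-S(C|B)$. Let $B$ increase to $A^c\setminus C$. Then~\eqref{eq:K} and Lemma~\ref{lem:cont} give the duality formula (cf.~\cite{LvL})
\begin{equation}\label{eq:dual}
S(C|\Rd(A)^C)=-S(C|A^c\setminus C).
\end{equation}
Finally, if $A_0\subset A_1$ and $G=A_1\setminus A_0$ is finite, put
\[
\delta(A_0,A_1)=S(G|A_0)+S(G|A_1^c).
\]
This is non-negative by~\eqref{eq:dual}, and it equals $\delta(A_1^c,A_0^c)$. The chain rule shows that
\begin{equation}\label{eq:add}
\delta(A_0,A_2)=\delta(A_0,A_1)+\delta(A_1,A_2)\qquad(A_0\subset A_1\subset A_2).
\end{equation}

\section{Haag duality}\label{sec:haag}
The main result is the following.

\begin{theorem}\label{thm:main}
Let $\omega$ be a periodic, exponentially clustering pure state, for instance a periodic gapped ground state. Suppose that it obeys the area law with constant $\sigma$.
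\begin{enumerate}[(i)]
\item A half-plane satisfies Haag duality unless its edge is parallel to a vector $u\in\Z^2$ with $0<|u|\le2\sigma/\log2$.
\item A cone $H_1\cap H_2$ satisfies Haag duality if and only if both half-planes $H_1$ and $H_2$ do.
\item There is $s\ge0$ such that $\R(\Lambda^c)'\subset\R(\Lambda^{+s})$ whenever $\Lambda$ is a cone, a half-plane, or the complement of a cone.
\end{enumerate}
\end{theorem}

We first treat failures of duality inside a strip along the boundary (Lemmas~\ref{lem:count} and~\ref{lem:transfer}). We then show that there are no others (Lemma~\ref{lem:gen}). Both steps rest on the next lemma, which holds for any pure state. The Hahn--Banach theorem is used to detect proper inclusions in~\cite[Lemma~2.3]{Liu} as well; what we need is the universal constant.

\begin{lemma}\label{lem:bit}
Let $\mc{P}\subsetneq\mc{Q}$ be attached to $A$, and let $\varepsilon>0$. There is a finite $C_0$ such that
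\[
S(C|\mc{P}^C)-S(C|\mc{Q}^C)\ge\log2-\varepsilon\qquad\text{for all finite }C\supset C_0.
\]
\end{lemma}
\begin{proof}
By the Hahn--Banach theorem there is a non-zero hermitian normal functional on $\mc{Q}$ that vanishes on $\mc{P}$. Its Jordan decomposition gives normal states $\varphi_0,\varphi_1$ of $\mc{Q}$ that have orthogonal supports and agree on $\mc{P}$. Extend them to normal states of $\alg{B}(\mc{H})$, adjoin a qubit $\mc{X}=M_2(\mathbb{C})$, and let $\rho=\frac12\sum_i|i\rangle\langle i|\otimes\varphi_i$. Then $S(\mc{X}|\mc{P})_\rho=\log2$. On the other hand $S(\mc{X}|\mc{Q})_\rho\le0$, because the support projection of $\varphi_0$ in $\mc{Q}$ determines $i$.

Approximate $\rho$ by a state of finite rank, and purify that state with a further matrix algebra $\mc{Y}$. By the Alicki--Fannes inequality we obtain a unit vector $\Psi$ with
\[
S(\mc{X}|\mc{P})_\Psi-S(\mc{X}|\mc{Q})_\Psi>\log2-\varepsilon.
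\]
In an irreducible representation the local unitaries have dense orbits on the unit sphere, by Kadison's transitivity theorem. So we may assume that $\Psi=U(e\otimes\Omega)$, where $e$ is a unit vector of the auxiliary system and $U\in\mc{X}\otimes\mc{Y}\otimes\alg{A}(C_0)$ is unitary, with $C_0$ finite.

Let $C\supset C_0$ be finite and $\mc{N}\in\{\mc{P},\mc{Q}\}$. Unitary invariance and the chain rule give
\begin{align*}
S(C|\mc{N}^C)&=S(\mc{X}\otimes\mc{Y}\otimes\alg{A}(C)|\mc{N}^C)_\Psi\\
&=S(C\cap A|\mc{N}^C)_\Psi+S(\mc{X}|\mc{N})_\Psi+S(\mc{Y}\otimes\alg{A}(C\setminus A)|\mc{X}\vee\mc{N})_\Psi.
\end{align*}
On passing from $\mc{P}$ to $\mc{Q}$ the first and third terms do not increase, and the second drops by more than $\log2-\varepsilon$.
\end{proof}

Taking $\mc{P}=\R(A)$ and $\mc{Q}=\Rd(A)$ and using~\eqref{eq:dual}, we recover the criterion of Liu and van Luijk~\cite{LvL}, again for any pure state.

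\begin{corollary}\label{cor:crit}
A region $A$ satisfies Haag duality if and only if $\delta(A\setminus C,A\cup C)=0$ for all finite $C$.
\end{corollary}

For the rest of this section $\omega$ is as in Theorem~\ref{thm:main}. Lattice translations are then implemented by unitaries fixing $\Omega$, so Lemma~\ref{lem:bit} can be applied to many translates of an inclusion at once.

\begin{lemma}\label{lem:count}
Let $H$ be a half-plane and $\eta>0$. If $H$ is rational, assume that $\eta=1/|u|$, where $u$ is a primitive lattice vector along its edge. If
\[
\mc{P}_0\subsetneq\mc{P}_1\subsetneq\dots\subsetneq\mc{P}_k\subset\R(H^{+\eta})
\]
and the $\mc{P}_i$ are attached to $H$, then $k\log2\le2\sigma\eta$.
\end{lemma}
\begin{proof}
Let $n$ be the outer normal. Put $\eta'=\eta$ in the rational case, and take any $\eta'>\eta$ otherwise. There are $z_j\in\Z^2$, $j\in\Z$, such that $z_j-j\eta'n$ is bounded and $n\cdot(z_{j+1}-z_j)\ge\eta$. In the rational case this holds because $n\cdot\Z^2=\eta\Z$. In the irrational case, minimality of the linear flow on the torus shows that every sufficiently long rectangle of width $\eta'-\eta$ parallel to the edge contains a lattice point.

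Let $\mc{P}_{i,j}$ be the translate of $\mc{P}_i$ by $z_j$. Since
\[
\mc{P}_{k,j}\subset\R(H^{+\eta}+z_j)\subset\R(H+z_{j+1})\subset\mc{P}_{0,j+1},
\]
these algebras form a single increasing chain. Choose one finite set $C_0\subset\Gamma$ in Lemma~\ref{lem:bit} for all $k$ given inclusions. Let $C$ be the disc of diameter $L$ about the origin. It contains $C_0+z_j$ for $L/\eta'-O(1)$ values of $j$. Along the chain, $S(C|\mc{P}_{i,j}^C)$ decreases and stays in $[-S(C),S(C)]$. Hence
\[
k\,(L/\eta'-O(1))(\log2-\varepsilon)\le2S(C)\le2\sigma(1+L).
\]
Now let $L\to\infty$, then $\varepsilon\to0$ and $\eta'\to\eta$.
\end{proof}

To pass between half-planes and cones we need a simple consequence of periodicity. Let $G$ be bounded and $z\in\Z^2$, with the sets $G+jz$ pairwise disjoint. If $A$ is disjoint from $G$ and contains $G+jz$ for all $j\ge1$, the chain rule gives
\begin{equation}\label{eq:stack}
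N\,S(G|A)\le S\Bigl(\bigcup_{j=0}^{N-1}(G+jz)\Bigr).
\end{equation}
If these unions are convex, it follows that $S(G|A)\le\sigma|z|$, however large $G$ is.

\begin{lemma}\label{lem:transfer}
Let $H$ be a half-plane, $D$ a rational half-plane transverse to $H$, and $w>0$. Let $A,W,F$ be disjoint regions such that, up to finitely many sites,
\[
A\cap D=H\cap D,\qquad W\cap D=\emptyset,\qquad F\subset(H^{+w}\setminus H)\cap D.
\]
Then $I(F:W|A)<\infty$ and $\K(A\cup W,F)=\K(A,F)\vee\R(W)$.
\end{lemma}
\begin{proof}
For the first claim we may assume that the three relations hold exactly. Choose $z\in\Z^2$ along the edge of $D$ with $H^{+w}\subset H+z$. Let $G_\ell$ be the parallelogram of points of $((H+z)\setminus H)\cap D$ within distance $\ell$ of that edge. For $j\ge1$ we have $G_\ell-jz\subset A$ and $G_\ell+jz\subset B:=D\setminus(H+z)$. Since $B$ is disjoint from $A\cup W$, equation~\eqref{eq:dual} implies $S(G_\ell|A\cup W)\ge-S(G_\ell|B)$. Thus, by~\eqref{eq:stack},
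\[
I(G_\ell:W|A)\le S(G_\ell|A)+S(G_\ell|B)\le2\sigma|z|.
\]
The sets $G_\ell$ exhaust $F$, so the first claim follows.

The algebras $\mc{P}=\K(A,F)\vee\R(W)\subset\mc{Q}=\K(A\cup W,F)$ are attached to $A\cup W$. By Lemma~\ref{lem:bit} it suffices to show that $S(C|\mc{P}^C)\le S(C|\mc{Q}^C)$ for every finite $C$. Removing $C$ from $A$, $W$ and $F$ replaces $\mc{P},\mc{Q}$ by $\mc{P}^C,\mc{Q}^C$, so assume that $C$ is disjoint from these regions. Let $W_n\uparrow W$ and $F_m\uparrow F$ be finite, and put $T_m=F\setminus F_m$. By the chain rule,
\begin{align*}
S(C|A\cup W_n\cup T_m)-S(C|A\cup W\cup T_m)&\le I(C\cup F:W\setminus W_n|A\cup W_n)\\
&=I(C\cup F:W|A)-I(C\cup F:W_n|A).
\end{align*}
Call the right-hand side $\varepsilon_n$. It is independent of $m$, and it tends to zero by the first claim. Letting $m\to\infty$ and using Lemma~\ref{lem:cont}, we get
\[
S(C|\K(A\cup W_n,F))\le S(C|\mc{Q})+\varepsilon_n.
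\]
Since $\K(A\cup W_n,F)=\K(A,F)\otimes\alg{A}(W_n)\subset\mc{P}$, this completes the proof.
\end{proof}

Two instances will be used. If $H$ and $J$ are transverse half-planes and $F=(H^{+w}\setminus H)\cap J$, then
\begin{align}
\K(H,F)&=\K(H\cap J,F)\vee\R(H\setminus J),\label{eq:T1}\\
\K(H\cup J^c,F)&=\K(H,F)\vee\R(J^c\setminus H).\label{eq:T2}
\end{align}
In both cases the edge of $D$ is a line of rational direction through the apex of $H\cap J$. For~\eqref{eq:T1} it passes through the interior of $H\cap J$, and for~\eqref{eq:T2} through the interior of $J\setminus H$. We take for $D$ the side containing the unbounded part of $F$.

We turn to the second step. It is convenient to have invariance under all real translations, so for Borel regions we define
\[
\bar S(X|A)=\int_{[0,1)^2}S(X+y\,|\,A+y)\,dy,
\]
and likewise $\bar I$ and $\bar\delta$. The integrands are bounded and $\Z^2$-periodic. They are measurable, being limits of Borel functions with finitely many values. The averages are invariant under $\mathbb{R}^2$ and satisfy the linear entropy relations above, including~\eqref{eq:area}, and~\eqref{eq:stack} for any real $z$.

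In the next two lemmas $(x_1,x_2)$ are orthonormal coordinates, not necessarily aligned with the lattice. Put
\[
G_{\ell,\lambda}=[-\ell,\ell]\times[0,\lambda),\qquad Y_{\ell,\lambda}^\theta=\{x:\dist(x,G_{\ell,\lambda})\ge\theta\lambda\}.
\]
Clustering decouples $G_{\ell,\lambda}$ from $Y^\theta_{\ell,\lambda}$ when $\theta$ is large, by a dimension count familiar from one-dimensional area laws~\cite{BH}. The area law lets us reach small $\theta$.

\begin{lemma}\label{lem:thin}
For all $\ell,\theta>0$ we have $\liminf_{\lambda\to\infty}\lambda^{-1}\bar I(G_{\ell,\lambda}:Y^\theta_{\ell,\lambda})=0$.
\end{lemma}
\begin{proof}
We suppress $\ell$. Let $G$ be any translate of $G_\lambda$; it has $O(\lambda)$ sites. Let $Y$ be a finite region at distance at least $M\lambda$ from it. Expanding in matrix units of $\alg{A}(G)$, we see from~\eqref{eq:cluster} that the state on $G\cup Y$ is within $d^{2|G|}e^{c|G|-\mu M\lambda}$ of the product of its marginals. Fix $M$ such that this is at most $e^{-\lambda}$ for large $\lambda$. The Alicki--Fannes inequality then gives
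\begin{equation}\label{eq:far}
\bar I(G_\lambda:Y_\lambda^M)\le1\qquad\text{for all large }\lambda.
\end{equation}
We shall also use the following consequence of the chain rule, for disjoint regions $G^1,\dots,G^p,Y$:
\begin{equation}\label{eq:super}
\bar I\Bigl(\bigcup_iG^i:Y\Bigr)\ge\sum_i\Bigl[\bar I(G^i:Y)-\bar I\Bigl(G^i:\bigcup_{j>i}G^j\Bigr)\Bigr].
\end{equation}

We first claim that for every $\eta>0$
\begin{equation}\label{eq:half}
\liminf_{\lambda\to\infty}\lambda^{-1}\bar I(G_\lambda:\{x_1\ge\eta\lambda\})=0.
\end{equation}
Otherwise there is $\alpha>0$ such that this mutual information is at least $\alpha\lambda+1$ for all large $\lambda$. Choose large $\lambda_1<\dots<\lambda_k$ with $\eta(\lambda_{i+1}-\lambda_i)\ge M\lambda_i+2\ell$. For $L>0$ consider the rectangles
\[
G_{\lambda_i}+\bigl(-\eta\lambda_i,\ j(M+1)\lambda_i\bigr),\qquad1\le i\le k,\quad0\le j<\Bigl\lfloor\frac{L}{(M+1)\lambda_i}\Bigr\rfloor,
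\]
listed in order of increasing $i$. A rectangle of length $\lambda_i$ has distance at least $M\lambda_i$ from all later ones. Take $Y=\{x_1\ge0\}$. By~\eqref{eq:far}, each such rectangle contributes at least $\alpha\lambda_i$ to~\eqref{eq:super}. All the rectangles lie in a convex set of diameter $L+O(1)$ disjoint from $Y$. Hence
\[
2\sigma L\ge\frac{k\alpha L}{M+1}-O(1)\qquad(L\to\infty).
\]
This is false for large $k$, which proves~\eqref{eq:half}.

Now fix an integer $p$ and put $\eta=\theta/(4p)$. Apply~\eqref{eq:super} to
\[
G^i=G_\lambda+\bigl((i-1)(\eta\lambda+\ell),0\bigr),\quad 1\le i\le p,\qquad Y=Y_\lambda^{\theta/2}.
\]
For large $\lambda$ all the shifts are shorter than $\theta\lambda/2$. So $Y$ is disjoint from the convex hull of the $G^i$, and contains every point at distance at least $\theta\lambda$ from any given $G^i$. We obtain
\[
2\sigma\bigl(1+2\ell+(1+\theta)\lambda\bigr)\ge p\bigl[\bar I(G_\lambda:Y^\theta_\lambda)-\bar I(G_\lambda:\{x_1\ge\eta\lambda\})\bigr].
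\]
By~\eqref{eq:half}, the lower limit in the lemma is at most $2\sigma(1+\theta)/p$, and $p$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:gen}
Let $\Lambda$ be a cone or a half-plane, and let $B_y=\Lambda^c+y$. For almost every $y\in\mathbb{R}^2$,
\begin{equation}\label{eq:gen}
\Rd(B_y)=\bigvee_{w>0}\bigl(\Rd(B_y)\cap\R(B_y^{+w})\bigr).
\end{equation}
\end{lemma}
\begin{proof}
For almost every $y$ no site lies on the boundary of $B_y$. So we may translate $\Lambda$ and choose coordinates such that $\Lambda=\{g<0\}$, where $g(x)=x_2+\kappa|x_1|$ and $\kappa\ge0$. Put $B=\Lambda^c$ and
\[
F_\ell=\{|x_1|\le\ell,\ 0\le g<\lambda\},\qquad\Delta(\lambda)=\lim_{\ell\to\infty}\bar\delta(\Lambda,\Lambda\cup F_\ell).
\]
The limit is monotone by~\eqref{eq:add}. We show that $\liminf_{\lambda\to\infty}\Delta(\lambda)/\lambda=0$, and then that $\Delta$ would grow linearly if the lemma were false.

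\emph{Upper bound.} By definition,
\[
\bar\delta(\Lambda,\Lambda\cup F_\ell)=\bar S(F_\ell|\Lambda)+\bar S(F_\ell|B\setminus F_\ell).
\]
By subadditivity and the area law,
\[
h(\ell):=\lim_{\lambda\to\infty}\bar S(G_{\ell,\lambda})/\lambda=\inf_{\lambda>0}\bar S(G_{\ell,\lambda})/\lambda\le\sigma.
\]
Let $h=\sup_\ell h(\ell)$; this is an analogue of Milnor's directional entropy~\cite{Mil}. Apply~\eqref{eq:stack} to $F_\ell$ and $z=(0,-\lambda)$. The union occurring there differs from a translate of $G_{\ell,N\lambda}$ in a number of sites that is bounded in $N$. Hence
\begin{equation}\label{eq:up1}
\bar S(F_\ell|\Lambda)\le\lambda h\qquad\text{for all }\ell.
\end{equation}

Next let $\ell>\ell_0>0$. The set $F_\ell\setminus F_{\ell_0}$ consists of two parallelograms. The right one, $Q$, has sides $p=(\ell-\ell_0)(1,-\kappa)$ and $q=(0,\lambda)$. For integers $i,j$, the tile $Q+ip+jq$ lies in $B\setminus F_\ell$ if $j>0$, and also if $j=0$ and $i>0$. Expand the entropy of an $N\times N$ block of tiles by the chain rule, in decreasing lexicographic order of $(j,i)$. With the area law this gives $N^2\bar S(Q|B\setminus F_\ell)\le O(N)$. So $\bar S(Q|B\setminus F_\ell)\le0$, and the same holds for the left parallelogram. Therefore
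\begin{equation}\label{eq:up2}
\bar S(F_\ell|B\setminus F_\ell)=\bar S(F_\ell\setminus F_{\ell_0}|B\setminus F_\ell)+\bar S(F_{\ell_0}|B\setminus F_{\ell_0})\le\bar S(F_{\ell_0}|B\setminus F_{\ell_0}).
\end{equation}

Let $G$ and $Y$ be the translates of $G_{\ell_0,\lambda}$ and $Y^\theta_{\ell_0,\lambda}$ by $(0,\theta\lambda)$. Then $Y^c$ is bounded and contained in $B$, so purity gives
\[
\bar S(G|B\setminus G)\le\bar S(G|Y^c\setminus G)=-\bar S(G|Y)\le\bar I(G:Y)-\lambda h(\ell_0).
\]
The quantity $S(X|B\setminus X)$ changes by at most $\log d$ when a site of $B$ is added to $X\subset B$. Any translate of the symmetric difference of $F_{\ell_0}$ and $G$ has $O(\theta\lambda+1)$ sites. With~\eqref{eq:up1} and~\eqref{eq:up2} we find
\[
\Delta(\lambda)\le\lambda(h-h(\ell_0))+\bar I(G:Y)+c'(\theta\lambda+1),
\]
where $c'$ does not depend on $\theta$ or $\lambda$. Divide by $\lambda$ and apply Lemma~\ref{lem:thin}. Then let $\theta\to0$, and finally choose $\ell_0$ with $h(\ell_0)$ close to $h$. This gives $\liminf_{\lambda\to\infty}\Delta(\lambda)/\lambda=0$.

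\emph{Lower bound.} Let $\mc{P}_y$ be the right-hand side of~\eqref{eq:gen}. It is attached to $B_y$. For a disc $C$ about the origin put
\[
\gamma(y)=S(C+y\,|\,\mc{P}_y^{C+y})-S(C+y\,|\,\Rd(B_y)^{C+y})\ge0.
\]
This function is periodic, and measurable by~\eqref{eq:K} and Lemma~\ref{lem:cont}. Let $\bar\gamma$ be its average. Put $T_{w,\ell}=\{|x_1|>\ell,\ -w\le g<0\}$. As $\ell\to\infty$, the algebras $\R((B\cup T_{w,\ell})+y)$ decrease to a subalgebra of $\mc{P}_y$. Lemma~\ref{lem:cont} and~\eqref{eq:dual} thus give, for every $w>0$,
\begin{equation}\label{eq:low}
\bar S(C|\Lambda\setminus C)+\lim_{\ell\to\infty}\bar S\bigl(C\,|\,(B\cup T_{w,\ell})\setminus C\bigr)\ge\bar\gamma.
\end{equation}

Choose $b$ with $|g|<b/2$ on $C$. For $1\le j\le N:=\lfloor\lambda/b\rfloor-1$, let
\[
C_j=C+(0,jb),\qquad X_j=\bigl(\Lambda\cup\{|x_1|\le\ell,\ g<jb\}\bigr)\setminus C_j.
\]
For large $\ell$ we have
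\[
\Lambda\subset X_1\subset X_1\cup C_1\subset X_2\subset\dots\subset X_N\cup C_N\subset\Lambda\cup F_\ell.
\]
Translation by $(0,-jb)$ maps $X_j$ into $\Lambda\setminus C$, and $(X_j\cup C_j)^c$ onto $(B\cup T_{jb,\ell})\setminus C$. So~\eqref{eq:low} shows that $\liminf_{\ell\to\infty}\bar\delta(X_j,X_j\cup C_j)\ge\bar\gamma$. By~\eqref{eq:add}, $\Delta(\lambda)\ge(\lambda/b-2)\bar\gamma$.

The two bounds force $\bar\gamma=0$. Hence for almost every $y$ we have $\gamma(y)=0$ for all discs of integer radius, and $\mc{P}_y=\Rd(B_y)$ by Lemma~\ref{lem:bit}.
\end{proof}

Combining Lemmas~\ref{lem:count} and~\ref{lem:gen} settles the case of half-planes.

\begin{lemma}\label{lem:halfplane}
Part (i) of Theorem~\ref{thm:main} holds. Moreover, there is $s\ge0$ such that $\Rd(H)\subset\R(H^{+s})$ for every half-plane $H$.
\end{lemma}
\begin{proof}
Suppose that the direction of $H$ is not one of those excluded in (i). Then Lemma~\ref{lem:count} applies with some $\eta$ such that $2\sigma\eta<\log2$. It gives $\Rd(H)\cap\R(H^{+\eta})=\R(H)$, and the same for all translates of $H$. Since $\Rd(H)\subset\Rd(H^{+j\eta})$ for $j\ge0$, we can remove one strip of width $\eta$ at a time and get $\Rd(H)\cap\R(H^{+w})=\R(H)$ for all $w>0$. By Lemma~\ref{lem:gen}, almost every translate of $H$ satisfies Haag duality. In particular some $H^{+w}$ does. Then $\Rd(H)\subset\R(H^{+w})$, and so $\Rd(H)=\R(H)$.

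Now let $H$ be rational, with primitive vector $u$ and outer normal $n$. The sets $H_j=H+jn/|u|$, $j\in\Z$, are lattice translates of $H$. Write $\mc{N}_j=\R(H_j)$ and $\widehat{\mc{N}}_j=\Rd(H_j)$. Since $n\cdot\Gamma$ is discrete, the translates of $H$ that contain the same sites as $H$ have positive measure. So~\eqref{eq:gen} holds for $H$, and likewise for $H^c$. Taking commutants in the second case, we have
\begin{equation}\label{eq:two}
\widehat{\mc{N}}_0=\bigvee_{j\ge0}(\widehat{\mc{N}}_0\cap\mc{N}_j),\qquad\mc{N}_0=\bigcap_{j\ge0}(\mc{N}_0\vee\widehat{\mc{N}}_{-j}).
\end{equation}
The algebras $\mc{L}_j=\mc{N}_0\vee(\widehat{\mc{N}}_{-j}\cap\mc{N}_1)$, $j\ge0$, are attached to $H$ and contained in $\mc{N}_1$. They decrease to $\mc{N}_0$ by~\eqref{eq:two}. By Lemma~\ref{lem:count} only finitely many of them are distinct, so $\mc{L}_m=\mc{N}_0$ for some $m$. Thus $\widehat{\mc{N}}_{-m}\cap\mc{N}_1\subset\mc{N}_0$. Translating, we get
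\[
\widehat{\mc{N}}_0\cap\mc{N}_{j+1}\subset\widehat{\mc{N}}_{j-m}\cap\mc{N}_{j+1}\subset\mc{N}_j\qquad(j\ge m).
\]
The first identity in~\eqref{eq:two} now shows that $\widehat{\mc{N}}_0\subset\mc{N}_m$.

Only finitely many directions are excluded in (i). For each of them the half-planes determine finitely many sets of sites up to lattice translation. Hence one $s$ works for all half-planes.
\end{proof}

The boundary of a cone contains only one end of each edge. For the ``only if'' in (ii) we must therefore compare the two ends. Let $u\ne0$ be a vector along the edge of $H$. We call $(H,u)$ \emph{regular} if
\[
\K\bigl(H,(H^{+w}\setminus H)\cap\{x\cdot u\ge0\}\bigr)=\R(H)\qquad\text{for all }w>0.
\]

\begin{lemma}\label{lem:ends}
If $u\in\Z^2$ and both $(H,u)$ and $(H^c,u)$ are regular, then $H$ satisfies Haag duality.
\end{lemma}
\begin{proof}
For finite $C$ we have $\delta(H\setminus C,H\cup C)=\delta(H^c,H^c\cup C)+\delta(H,H\cup C)$. By Corollary~\ref{cor:crit} and symmetry, it is enough to show that $\delta(H,H\cup C)=0$ for every finite set of sites $C\subset H^c$.

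Choose $w\ge s$ with $C\subset F:=H^{+w}\setminus H$. Put $F_{\ge m}=F\cap\{x\cdot u\ge m|u|^2\}$ and $F_{<m}=F\setminus F_{\ge m}$, and let $W=F_{<0}$. Lemma~\ref{lem:halfplane}, Lemma~\ref{lem:transfer} with $D=\{x\cdot u\ge0\}$, and regularity give
\[
\Rd(H)\subset\K(H\cup W,F_{\ge0})=\K(H,F_{\ge0})\vee\R(W)=\R(H\cup W).
\]
So $\Rd(H)=\K(H,W)$. By~\eqref{eq:dual}, \eqref{eq:K} and Lemma~\ref{lem:cont},
\[
\delta(H,H\cup C)=\lim_{m\to\infty}I(C:F_{<-m}|H)\le\lim_{m\to\infty}I(F_{\ge m}:W|H),
\]
where we translated by multiples of $u$ in the last step. For finite $W_n\uparrow W$ the chain rule gives
\[
I(F_{\ge m}:W|H)\le I(W_n:F_{\ge m}|H)+\bigl[I(F_{\ge0}:W|H)-I(F_{\ge0}:W_n|H)\bigr].
\]
As $m\to\infty$ the first term tends to zero, by regularity and Lemma~\ref{lem:cont}. The bracket tends to zero as $n\to\infty$, because $I(F_{\ge0}:W|H)<\infty$ by Lemma~\ref{lem:transfer}.
\end{proof}

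It remains to assemble these results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i), and part (iii) for half-planes, are Lemma~\ref{lem:halfplane}. For a half-plane $H$, put $H^*=H$ if $H$ satisfies Haag duality and $H^*=H^{+s}$ otherwise. Then $\Rd(H)\subset\R(H^*)$. We claim that for transverse half-planes
\begin{equation}\label{eq:union}
\Rd(H_1\cup H_2)\subset\R(H_1^*\cup H_2^*).
\end{equation}
Equation~\eqref{eq:T2}, with $H=H_1$ and $J=H_2^c$, shows that
\[
\Rd(H_1\cup H_2)\cap\R(H_1^{+w}\cup H_2)\subset\Rd(H_1)\vee\R(H_2)\subset\R(H_1^*\cup H_2).
\]
Apply this first to the pair $(H_1,H_2^{+w})$ and then to the pair $(H_2,H_1^*)$. For $B=H_1\cup H_2$ the result is
\begin{equation}\label{eq:rel}
\Rd(B)\cap\R(B^{+w})\subset\R(H_1^*\cup H_2^*)\qquad\text{for all }w>0.
\end{equation}
The corresponding statement holds for every translate of $B$. By Lemma~\ref{lem:gen}, $\Rd(B+y)\subset\R(B^{+s}+y)$ for almost every $y$. The vectors $y$ with $B\subset B+y$ form a set of positive measure. Hence $\Rd(B)\subset\R(B^{+w})$ for some $w$, and~\eqref{eq:union} follows from~\eqref{eq:rel}.

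Since duality passes to complements, \eqref{eq:union} gives the ``if'' part of (ii). It also gives (iii) for complements of cones. For a cone $\Lambda=H_1\cap H_2$, apply it to $B=(H_1^{+s}\cap H_2^{+s})^c$, for which $B^{+s}=\Lambda^c$. Taking commutants gives $\Rd(\Lambda)\subset\R(H_1^{+s}\cap H_2^{+s})$. This region exceeds $\Lambda^{+s}$ by finitely many sites, which can be discarded by~\eqref{eq:K}. This proves (iii).

Finally, suppose that a cone $H\cap J$ satisfies Haag duality. We show that $H$ does. By (i) we may assume that $H$ is rational. Let $u\in\Z^2$ point along the side of the cone that lies on the edge of $H$. In~\eqref{eq:T1} we have $\K(H\cap J,F)=\R(H\cap J)$, so $\K(H,F)=\R(H)$. Hence $(H,u)$ is regular.

Now choose an irrational half-plane $J_1$ that contains $tu$ for all large $t$, and let $F=(H^{+s}\setminus H)\cap J_1$. By (i), \eqref{eq:union}, \eqref{eq:T2} and the regularity of $(H,u)$,
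\[
\Rd(H\cup J_1^c)=\K(H\cup J_1^c,F)=\R(H\cup J_1^c).
\]
So the cone $H^c\cap J_1$ satisfies Haag duality. By the previous paragraph $(H^c,u)$ is regular as well, and Lemma~\ref{lem:ends} completes the proof.
\end{proof}

\section{Cluster chains and the toric code}\label{sec:ex}
Call a direction \emph{exceptional} if some half-plane with its edge in that direction violates Haag duality. By Theorem~\ref{thm:main} the exceptional directions are rational and finite in number. We now show that nothing more can be said in general. The mechanism is the one found for the two-dimensional cluster state in~\cite{Liu}, which is also responsible for spurious topological entanglement entropy~\cite{WDC}.

We use the standard formula for stabilizer states: a finite set of $q$ qubits has entropy $(q-r)\log2$, where $2^r$ is the number of stabilizers supported in it.

\begin{theorem}
Every finite set of rational directions is the set of exceptional directions of a periodic gapped ground state on $\Z^2$ that obeys the area law. For a single direction with primitive vector $u$ one can take $\sigma=6|u|\log2$. Thus the bound in Theorem~\ref{thm:main}(i) is optimal up to a factor of at most $12$.
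\end{theorem}
\begin{proof}
Given $u$, choose $v\in\Z^2$ with $\det(u,v)=1$ and $|v|,|v+u|\le\sqrt2\,|u|$. Put qubits $a_x,b_x$ at each $x\in\Z^2$, and join $a_x$ to $b_{x+v}$ and to $b_{x+v+u}$. The resulting graph is a disjoint union of chains. Each chain has its $a$-qubits on one lattice line parallel to $u$ and its $b$-qubits on the next. Let $\omega$ be the graph state. Its stabilizers are generated by the products of a Pauli $X$ on one qubit with Pauli $Z$ on the two neighbours, and it is the unique gapped ground state of minus the sum of these generators.

For primitive $z$, at most $|z|\diam X+1$ lattice lines parallel to $z$ meet a bounded convex set $X$. Hence at most $4(\sqrt2\,|u|\diam X+1)$ edges of the graph leave $X$. Each contributes at most $\log2$ to $S(X)$, which gives the stated $\sigma$.

The state is a product over the chains, so $\delta$ is a sum over the chains. Suppose that the edge of $H$ is not parallel to $u$. Then it cuts finitely many edges of each chain. The state of a chain thus differs by a local unitary from a product of pure states on the two sides. It satisfies duality and contributes zero, so $H$ satisfies duality by Corollary~\ref{cor:crit}.

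If the edge is parallel to $u$, it separates the $a$-qubits of one chain from its $b$-qubits. No non-trivial finitely supported stabilizer lives on the $a$-qubits alone or on the $b$-qubits alone. Exactly one lives on a given qubit $a$ together with the $b$-qubits. So $a$ has conditional entropy $\log2$ given the other $a$-qubits, and $0$ given the $b$-qubits. The chain therefore contributes at least $\log2$ to $\delta(H\setminus C,H\cup C)$ when $C$ is the site of $a$, and duality fails.

For several directions, take the tensor product of these states and use the additivity of $\delta$ again.
\end{proof}

In a concrete model the finitely many directions left open by Theorem~\ref{thm:main} can be examined with Corollary~\ref{cor:crit}. For the toric code the computation works for arbitrary regions. The sites are now the bonds of the square lattice, and we view a set of bonds as a graph on the vertex set $\Z^2$. Such a graph \emph{has at most one end} if deleting finitely many bonds never leaves two infinite components.

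\begin{theorem}
In the translation-invariant ground state of the toric code, a set $\Lambda$ of bonds satisfies Haag duality if and only if each of $\Lambda$ and $\Lambda^c$ has at most one end.
\end{theorem}
\begin{proof}
A finitely supported stabilizer is a product of Pauli $Z$ over a finite union of cycles and of Pauli $X$ over the bonds leaving a finite set of vertices. Let $e$ be a bond, and partition the other bonds into $A$ and $B$. For the endpoints of $e$ there are three possibilities: they are joined in $A$; they lie in different components of $A$, at least one of them finite; or they lie in different infinite components. Let $j(A)$, $f(A)$, $i(A)$ be the respective indicators, so that $j+f+i=1$.

Adding $e$ to $A$ creates an independent stabilizer of $Z$-type exactly when $j(A)=1$, and one of $X$-type exactly when $f(B)=1$. Hence $S(e|A)=(1-j(A)-f(B))\log2$. Adding the same formula with $A$ and $B$ exchanged gives
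\[
\delta(A,A\cup\{e\})=(i(A)+i(B))\log2.
\]
If $\Lambda$ and $\Lambda^c$ have at most one end, this vanishes whenever $A$ differs from $\Lambda$ in finitely many bonds. Duality follows from~\eqref{eq:add} and Corollary~\ref{cor:crit}.

Conversely, suppose that $\Lambda\setminus C$ has two infinite components for some finite $C$. Add the bonds of a path between them one at a time. At the step where they merge we have $i(A)=1$, so duality fails. The same argument applies to $\Lambda^c$.
\end{proof}

A cone in the sense of~\cite{Naa} consists of the bonds meeting an open convex sector. Far from the apex, every bond of the cone is connected to the bulk of the sector by steps away from the nearest boundary ray, and similarly for the complement. So both graphs have one end, and we recover the duality theorem of~\cite{Naa}. A union of two separated cones has two ends, which gives the failure of duality found in~\cite{Naa2}.

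\end{document}
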